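\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}

\title{Dimension-free normal approximation of\\ empirical Wasserstein type distances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the optimal cost $T=\min_\pi\sum_i c(X_i,Y_{\pi(i)})$ of matching two samples of size $n$. The observations are smooth functions of latent Gaussian vectors of any dimension, and they may be dependent. For a bounded semiconcave cost we prove that the Kolmogorov distance from the standardized $T$ to the normal law is at most $C\log n/\sqrt{\Var T}$. The constant involves only the range of the cost, its semiconcavity and the strength of the dependence. A similar bound holds for unbounded smooth costs. The inequality covers equal and distinct distributions at once, and its order is optimal up to the logarithm. As a consequence, under the null hypothesis $W_2^2$ is asymptotically normal uniformly over all dimensions $d\geqslant5$, with no relation between $n$ and $d$, for standard Gaussian samples and for uniform samples in the cube. It is also asymptotically normal for every Gaussian law of rank at least five on a Hilbert space. For Gaussian samples we further treat $W_p$, $1\leqslant p<2$, and paired or serially dependent observations.

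\smallskip\noindent\texttt{Berry--Esseen bounds, Wasserstein distances, Random matching, High dimension, Dependent samples, Two-sample tests}.\\
60F05, 62G20, 60D05, 49Q22
\end{abstract}

\section{Introduction}

\subsection{Motivation}

On the real line two samples are optimally coupled through their order statistics. Berthet and Fort \cite{BF}, continuing \cite{BFK}, used this to find the weak limits of empirical Wasserstein type distances for a large class of convex costs and for paired samples. They exhibited two regimes. For distinct distributions the rate is $\sqrt n$ and the limit is typically normal. For equal distributions the limit is a non-Gaussian functional of Brownian bridges. A comparison test needs both regimes, one for its power and the other for its level.

In higher dimension there is no such formula. Del Barrio and Loubes \cite{dBL}, and then \cite{dBGL}, proved a central limit theorem (CLT) at rate $\sqrt n$ by linearizing the cost along the Kantorovich potentials. Their limiting variance vanishes when the two distributions are equal, and this case is among the open problems of the survey \cite[Section 7]{survey}. The first answers for continuous multivariate laws are recent. Feng and Mordant \cite{FM} and Feng \cite{Feng} treat the one-sample statistic $nW_2^2(\mu_n,\mu)$ for the uniform law on the flat torus. Its centered limit is non-Gaussian for $d=2,3$. It is asymptotically normal for $d\geqslant4$, with variance of order $\log n$ if $d=4$ and $n^{1-4/d}$ if $d\geqslant5$. These theorems are stated without a rate of normal approximation, for one distribution in a fixed dimension. Their proofs use Fourier analysis and the geometry of the optimal cells. For two samples, concentration estimates were obtained in \cite{DMT,GKT}. For a cost matrix with independent uniform entries, Mordant \cite{Mordant} proved a CLT through an exact change of variables.

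We show below that the normality of the two-sample statistic requires no information on the optimal matching, the potentials or the dimension. For a smooth cost it is enough that the variance be large. This follows from a single non-asymptotic inequality, valid under the null hypothesis and under all alternatives of the same smoothness. A CLT is thereby reduced to a lower bound on the variance, which we supply in several classical models.

The proof has two ingredients. First, as a function of the set of rows, the value of an assignment problem has second differences that are non-negative \cite{Shapley} and ultrametric. This is the gross substitutes property of mathematical economics, see \cite{RGP,HM}. We deduce from it a dimension-free bound on the Hessian of the Gaussian smoothing of the cost. A positive second variation in the masses is also central in \cite{Feng}, where it is the inverse of a graph Laplacian. Second, we prove a variant of the second order Poincar\'e inequality of Chatterjee \cite{Cha09}, see also \cite{NP}. The classical inequality involves the Hessian, which here is a singular measure, and the norm of the gradient, which can be much larger than the standard deviation. Our variant needs only smoothed Hessians and the standard deviation itself.

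\subsection{Setting}

Let $n\geqslant3$ and let $\mu_n,\nu_n$ be the empirical measures of $X_1,\dots,X_n$ and $Y_1,\dots,Y_n$. By Birkhoff's theorem their Wasserstein type distance for a cost $c$ satisfies
\[
nW_c(\mu_n,\nu_n)=\min_\pi\sum_{i=1}^n c(X_i,Y_{\pi(i)}),
\]
the minimum being over permutations. For $c(x,y)=|x-y|^p$ we write $T_p=nW_p^p(\mu_n,\nu_n)$. For a random variable $T$ with standard deviation $\sigma(T)\in(0,\infty)$ put
\[
\Delta(T)=\sup_{x\in\R}\big|\Prob\big(T-\E T\leqslant x\,\sigma(T)\big)-\Phi(x)\big|,
\]
where $\Phi$ is the standard normal distribution function. We write $a\lesssim b$ if $a\leqslant Cb$ for a \emph{universal} constant $C$, and $\preceq$ for the order on symmetric matrices.

\subsection{Overview}

Here are two consequences of our results under the null hypothesis. In both, the $2n$ observations are independent with common law $\mu$.

\begin{proposition}\label{p1}
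Let $\mu$ be the standard Gaussian law on $\R^d$ or the uniform law on $[0,1]^d$. Then $\Delta(T_2)\lesssim n^{-1/15}$ for all $n\geqslant3$ and all $d\geqslant5$.
\end{proposition}

\begin{proposition}\label{p2}
Let $\mu$ be a Gaussian law on a separable Hilbert space. If its covariance has rank at least five then $\Delta(T_2)\to0$. If the rank is infinite then $\Delta(T_2)=O(n^{-1/2+\varepsilon})$ for every $\varepsilon>0$.
\end{proposition}

Some limits of the method should be stated. As in \cite{dBL,FM,Feng} we center at the expectation. The two samples must have the same size. One of them may be replaced by $n$ fixed points, but the semi-discrete statistic $W_2^2(\mu_n,\mu)$ is not covered. Because of the logarithm in our bound, we do not treat the critical dimension four under the null hypothesis.

Section \ref{hyp} describes the assumptions and Section \ref{res} the results. Section \ref{app} draws statistical consequences, and Section \ref{proofs} contains the proofs.

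\section{Assumptions}\label{hyp}

\subsection{Assumption $(G)$}

The data are generated from latent variables $Z_i,Z_j'\in\R^k$, where $k$ is arbitrary.

\medskip\noindent
$(G)$\quad The vector $Z=(Z_1,\dots,Z_n,Z'_1,\dots,Z'_n)$ is Gaussian and its covariance satisfies $I\preceq\Sigma\preceq\rho I$.

\medskip\noindent
The mean is arbitrary and the lower bound $I$ is a normalization. Independent samples correspond to $\rho=1$. Independent pairs $(Z_i,Z_i')$ of standard vectors whose cross covariance has norm at most $r<1$ satisfy $(G)$ after rescaling, with $\rho=(1+r)/(1-r)$. Stationary sequences whose spectral density matrix is bounded above and below are covered as well.

\subsection{Assumptions $(C)$}

The costs $c_{ij}:\R^k\times\R^k\to\R$ are functions of the latent variables and may depend on the indices. We study
\begin{equation}\label{T}
T=\min_\pi\sum_{i=1}^n c_{i\pi(i)}(Z_i,Z'_{\pi(i)})
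\end{equation}
under one of the following two conditions, imposed for all $i,j$.

\medskip\noindent
$(C1)$\quad $0\leqslant c_{ij}\leqslant M$, and $w\mapsto\frac\Lambda2|w|^2-c_{ij}(w)$ is convex on $\R^{2k}$.

\smallskip\noindent
$(C2)$\quad $c_{ij}$ is differentiable and its gradient is $\Lambda$-Lipschitz.

\medskip\noindent
Under $(C2)$ we set
\[
L=\max_{i,j}\E|\nabla c_{ij}(Z_i,Z_j')|,\qquad
\omega=\max_{i,j}\E c_{ij}(Z_i,Z_j')-\min_{i,j}\E c_{ij}(Z_i,Z_j').
\]
For two independent i.i.d.\ samples and a common cost, $\omega=0$.

\begin{example}\label{regular}
Call a law on $\R^d$ \emph{regular} if it is the image of a standard Gaussian law under a bounded $C^2$ map with bounded first and second derivatives. For two regular laws, every $C^2$ cost on $\R^{2d}$ yields $(C1)$, up to an additive constant, with $M,\Lambda$ independent of $n$.

A positive $C^2$ density on $[0,1]^d$ is regular. Indeed the triangular map formed by its successive conditional distribution functions is a $C^2$ diffeomorphism of the cube that sends it to the uniform law. It suffices to compose the inverse map with $\Phi$ in each coordinate. The image of a regular law under any $C^2$ map is regular, so singular laws carried by smooth surfaces are allowed too.
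\end{example}

\section{Statement of the results}\label{res}

We always assume that $\sigma(T)>0$. Our main result is the following.

\begin{theorem}\label{main}
Assume $(G)$ and $(C1)$. Then
\[
\Delta(T)\leqslant 70\,\rho\,\frac{\Lambda+M\log n}{\sigma(T)}.
\]
\end{theorem}

\begin{corollary}\label{cor}
Consider independent i.i.d.\ samples from two regular laws, equal or not, and a $C^2$ cost. Then $T=nW_c(\mu_n,\nu_n)$ satisfies $\Delta(T)=O(\log n/\sigma(T))$. In particular $T$ is asymptotically normal whenever $\sigma(T)/\log n\to\infty$.
\end{corollary}

\begin{remark}
Only the logarithm can be improved. If $c(x,y)$ depends on $x$ alone then $T$ is a sum of i.i.d.\ variables. When these are non-lattice and skewed, $\Delta(T)$ has exact order $n^{-1/2}$, which is that of $1/\sigma(T)$. At the other extreme, for uniform samples on $[0,1]$ the variable $T_2$ has bounded variance and a non-Gaussian limit, a case covered by \cite{BF}.
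\end{remark}

In high dimension the range of a cost is much larger than its typical variation. The next statement takes this into account and allows unbounded costs.

\begin{theorem}\label{smooth}
Assume $(G)$ and $(C2)$. Then
\[
\Delta(T)\lesssim\frac{\rho\,\omega\log n+\rho^2(\Lambda+L)(\log n)^2}{\sigma(T)}.
\]
\end{theorem}

We now turn to models in which the variance can be bounded from below. For Gaussian samples the rate is governed by an effective dimension.

\begin{theorem}\label{hilbert}
Let the $2n$ observations be i.i.d.\ Gaussian in a separable Hilbert space, with covariance eigenvalues $\lambda_1\geqslant\lambda_2\geqslant\dots$. For $0<\lambda\leqslant\lambda_1$ put $\theta=\sum_l\min(1,\lambda_l^2/\lambda^2)$. Then
\[
\Delta(T_2)\lesssim\frac{\lambda_1}{\lambda}\,n^{-\frac12+\frac2\theta}(\log n)^2 .
\]
\end{theorem}

With $\lambda=\lambda_1$ the bound depends only on $n$ and on the stable rank $\sum_l\lambda_l^2/\lambda_1^2$. For the standard law on $\R^d$ it reads $n^{-1/2+2/d}(\log n)^2$. With $\lambda=\lambda_m$ we have $\theta\geqslant m$, which gives Proposition \ref{p2}.

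The next result allows dependence, unequal covariances and the non-smooth distances $W_p$, $p<2$.

\begin{theorem}\label{Wp}
Let $(X_1,\dots,X_n,Y_1,\dots,Y_n)$ be a centered Gaussian vector in $(\R^d)^{2n}$ with covariance $I\preceq\Sigma\preceq\rho I$. Let $1\leqslant p\leqslant2$ and
\[
\gamma=\frac12-\frac pd-\frac{2(2-p)}{d+2},
\]
so that $\gamma\geqslant1/70$ for $d\geqslant5$. Then
\[
\Delta(T_p)\lesssim\kappa\,n^{-\gamma}(\log n)^2+1_{\{p<2\}}\,n^{-2\gamma/3},
\]
where $\kappa=1$ if $\Sigma=I$, and $\kappa=\rho^3\sqrt d$ in general.
\end{theorem}

In particular $W_1$ between two independent standard Gaussian samples is asymptotically normal uniformly in $d\geqslant5$. Our last result concerns the classical matching problem in the cube.

\begin{theorem}\label{cube}
Consider independent i.i.d.\ samples with laws $\mu,\nu$ on $[0,1]^d$.

$(i)$ Suppose that both densities are at least $1/D$ and have $C^2$ norm at most $D$. Then
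\[
\Delta(T_2)\leqslant C(d,D)\,n^{-\frac12+\frac2d}\log n .
\]

$(ii)$ If $\mu=\nu$ is uniform then $\Delta(T_2)\lesssim n^{-\frac12+\frac3d}(\log n)^2$.
\end{theorem}

Proposition \ref{p1} follows from Theorem \ref{hilbert}, from $(i)$ for $d=5,6$, and from $(ii)$ for $d\geqslant7$.

\begin{remark}
The bound $(i)$ is uniform in $(\mu,\nu)$. It covers $\mu=\nu$, alternatives approaching the null hypothesis at any speed, and densities that agree on part of the cube. For fixed $\mu\neq\nu$ in this class, \cite[Theorem 4.1]{dBL} gives a CLT at rate $\sqrt n$ with positive variance, so $\liminf\sigma(T_2)^2/n>0$. Corollary \ref{cor} then yields $\Delta(T_2)=O(\log n/\sqrt n)$ in every dimension.
\end{remark}

\section{Applications}\label{app}

\subsection{Level and power of comparison tests}

Let $(m_0,\sigma_0)$ and $(m_1,\sigma_1)$ be the mean and standard deviation of $T$ under a specified null hypothesis and under an alternative. Let $z=\Phi^{-1}(1-\alpha)$, and reject when $T>m_0+z\sigma_0$. The level of this test is $\alpha$ and its power is $\Phi((m_1-m_0-z\sigma_0)/\sigma_1)$, each up to the corresponding error $\Delta(T)$. Thus two moments suffice to calibrate the test, including for high-dimensional and functional Gaussian data. In Theorem \ref{cube}$(i)$ with $d\geqslant5$ the power formula holds uniformly over the alternatives.

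\subsection{Inference from a few batches}

When the laws are unknown, split two i.i.d.\ samples into a fixed number $m\geqslant2$ of batches of size $n$, and compute $m$ independent copies of $T$. If $\Delta(T)\to0$, their Student statistic for the mean $\E T$ converges to the $t$ law with $m-1$ degrees of freedom. This gives a confidence interval for $\E W_c(\mu_n,\nu_n)$ that requires no estimate of the potentials. In the setting of Theorem \ref{cube}$(i)$ with $d\geqslant5$, it is valid without knowing whether $\mu=\nu$.

\section{Proofs}\label{proofs}

We denote by $P_sf(x)=\E f(x+\sqrt s\,g)$ the heat semigroup, where $g$ is a standard Gaussian vector.

\subsection{The case of bounded costs}

We prove Theorem \ref{main}.

\step0 We regard \eqref{T} as a function $T(z)$ on $\R^{2nk}$. Each variable occurs once in each sum, so $\frac\Lambda2|z|^2-T(z)$ is a maximum of convex functions. Hence
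\begin{equation}\label{upper}
\nabla^2P_sT\preceq\Lambda I,\qquad s>0.
\end{equation}
We have $\Lambda>0$, since a bounded concave function is constant. If $v$ is a supergradient of $c_{ij}$ at $w$, then
$0\leqslant c_{ij}(w-v/\Lambda)\leqslant M-|v|^2/(2\Lambda)$. So $c_{ij}$ is $\sqrt{2\Lambda M}$-Lipschitz and $T$ is $\sqrt{2n\Lambda M}$-Lipschitz.

The following elementary lemma will be used three times.

\begin{lemma}\label{perturb}
If $\|T-S\|_2\leqslant\eta$ and $\Delta(S)\leqslant K/\sigma(S)$, then
\[
\Delta(T)\leqslant\frac{2K}{\sigma(T)}+5\Big(\frac\eta{\sigma(T)}\Big)^{2/3}.
\]
\end{lemma}

\begin{proof}
We may assume that $\varepsilon=\eta/\sigma(T)\leqslant1/2$. Then $\sigma(S)\geqslant\sigma(T)/2$, and the two standardized variables are within $2\varepsilon$ in $L^2$. By Chebyshev's inequality they differ by more than $\varepsilon^{2/3}$ with probability at most $4\varepsilon^{2/3}$. Finally $\Phi$ is $1$-Lipschitz.
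\end{proof}

\step1 This step is deterministic. Let $(a_{ij})$ be an $n\times n$ matrix with entries in $[0,M]$. For a set $R$ of rows, let $f(R)$ be the least cost of matching the rows in $R$ to distinct columns. Write $f_0$, $f_i$ and $f_{ij}$ for the value of $f$ when no row, row $i$, or rows $i$ and $j$ are deleted. Put
\[
G_{ij}=f_0-f_i-f_j+f_{ij}\quad(i\neq j),\qquad G_{ii}=M .
\]

\begin{lemma}\label{ultra}
We have $0\leqslant f_0-f_i\leqslant M$, and the matrix $G$ is positive semidefinite.
\end{lemma}

\begin{proof}
Deleting a row does not increase $f$, and a new row can be given a free column at cost at most $M$. This proves the first claim and shows that $G_{ij}\leqslant M$.

Let $i\in R\setminus R'$ and superpose optimal matchings for $R$ and $R'$. In their symmetric difference the component of row $i$ is an alternating path starting at $i$. It ends either at a column or at a row $l\in R'\setminus R$. Exchanging the two matchings along this path preserves their total cost. In the two cases we get respectively
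\[
f(R)+f(R')\geqslant f(R-i)+f(R'+i),\qquad
f(R)+f(R')\geqslant f(R-i+l)+f(R'+i-l).
\]
Let $R'$ consist of all rows but $i,j$. If $R$ consists of all rows, only the first case can occur, and $G_{ij}\geqslant0$. If $R$ consists of all rows but $l$, with $l\notin\{i,j\}$, we get $f_l+f_{ij}\geqslant\min(f_{il}+f_j,\,f_i+f_{jl})$. This reads
\[
G_{ij}\geqslant\min(G_{il},G_{jl}).
\]
Hence for $0\leqslant t<M$ the relation $G_{ij}>t$ is an equivalence relation. Its indicator matrix consists of diagonal blocks of ones and is positive semidefinite. So is $G=\int_0^M(1_{\{G_{ij}>t\}})_{ij}\,dt$.
\end{proof}

\step2 We complement \eqref{upper} by a lower bound that involves neither $n$ nor $k$.

\begin{lemma}\label{hess}
For all $s>0$ we have $\nabla^2P_sT\succeq-(\Lambda+4M/s)I$ on $\R^{2nk}$.
\end{lemma}

\begin{proof}
Fix $z$, and let $\xi=(\xi_1,\dots,\xi_n,0,\dots,0)$ act on the row variables only. Put $h_i=\ip{\xi_i}{g_i}$. Apply Step 1 to the cost matrix at $z+\sqrt s\,g$, so that $f_0=T(z+\sqrt s\,g)$. Differentiating the Gaussian kernel gives
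\[
s\,\ip\xi{\nabla^2P_sT(z)\,\xi}=\sum_i\E\big[f_0\,(h_i^2-|\xi_i|^2)\big]+\sum_{i\neq j}\E[f_0\,h_ih_j].
\]
The variables $f_i$ and $f_{ij}$ do not depend on $g_i$. In the first sum we may therefore replace $f_0$ by $f_0-f_i\in[0,M]$, so this sum is at least $-M|\xi|^2$. In the second sum we may replace $f_0$ by $G_{ij}$. Lemma \ref{ultra} gives
\[
\sum_{i\neq j}G_{ij}h_ih_j\geqslant-M\sum_ih_i^2
\]
for every realization, so the second sum is at least $-M|\xi|^2$ as well. The same argument applies to the column variables.

Thus the matrix $\Lambda I-\nabla^2P_sT(z)$ has its two diagonal blocks bounded by $(\Lambda+2M/s)I$. It is positive semidefinite by \eqref{upper}, so it is bounded by twice its block diagonal part. The claim follows.
\end{proof}

\step3 We prove the variant of the second order Poincar\'e inequality. Let $(B_t)$ be a standard Brownian motion in $\R^N$, with filtration $(\mathcal F_t)$.

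\begin{proposition}\label{stein}
Let $f:\R^N\to\R$ be $C^3$ with bounded derivatives of orders one to three. Let $A$ be a bounded continuous field of symmetric matrices, and suppose that everywhere
\[
-A\preceq\nabla^2f\preceq A,\qquad P_sA\preceq b(s)I\quad(0\leqslant s\leqslant\tau).
\]
Put $S=f(B_\tau)$ and $\beta=\int_0^\tau b(s)\,ds$. Then $\Delta(S)\leqslant4\beta/\sigma(S)$.
\end{proposition}

\begin{proof}
Write $\sigma=\sigma(S)$, $H=\nabla^2f(B_\tau)$, $A_\tau=A(B_\tau)$ and
\[
u_t=\E[\nabla f(B_\tau)\mid\mathcal F_t],\qquad v_t=\E|u_t|^2,\qquad\Gamma=\int_0^\tau\ip{u_\tau}{u_t}\,dt .
\]
By the Clark--Ocone formula $S-\E S=\int_0^\tau\ip{u_t}{dB_t}$. Hence $\sigma^2=\int_0^\tau v_t\,dt=\E\Gamma$. The same formula for $\varphi(S)$ and the It\^o isometry give
\[
\E[(S-\E S)\varphi(S)]=\E[\varphi'(S)\,\Gamma]
\]
for every $\varphi$ with a bounded continuous derivative. For a continuous test function with values in $[0,1]$, Stein's equation has a solution whose derivative is bounded by $2$, see \cite[Chapter 3]{NP}. As in \cite{Cha09} it follows that
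\begin{equation}\label{kernel}
\Delta(S)\leqslant2\sqrt{\Var\Gamma}\,/\sigma^2 .
\end{equation}

Fix $t$. The Malliavin derivative of $\ip{u_\tau}{u_t}$ at time $r$ is $Hu_t+1_{\{r\leqslant t\}}\E[H\mid\mathcal F_t]\,u_\tau$. Its conditional expectation given $\mathcal F_r$ is $(1+1_{\{r\leqslant t\}})\,\E[Hu_t\mid\mathcal F_r]$. Therefore
\begin{equation}\label{varG}
\Var\ip{u_\tau}{u_t}\leqslant4\int_0^\tau\E\big|\E[Hu_t\mid\mathcal F_r]\big|^2\,dr .
\end{equation}
By polarization, $-A_\tau\preceq H\preceq A_\tau$ implies $\ip e{Hu}^2\leqslant\ip e{A_\tau e}\ip u{A_\tau u}$ for all vectors $e,u$. Moreover $\E[A_\tau\mid\mathcal F_r]=P_{\tau-r}A(B_r)\preceq b(\tau-r)I$. For an $\mathcal F_r$-measurable unit vector $e$, the conditional Cauchy--Schwarz inequality thus gives
\[
\ip e{\E[Hu_t\mid\mathcal F_r]}^2\leqslant b(\tau-r)\,\E\big[\ip{u_t}{A_\tau u_t}\mid\mathcal F_r\big].
\]
Choose $e$ parallel to $\E[Hu_t\mid\mathcal F_r]$ and take expectations. Since $u_t$ is $\mathcal F_t$-measurable, $\E\ip{u_t}{A_\tau u_t}\leqslant b(\tau-t)v_t$. We obtain
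\[
\E\big|\E[Hu_t\mid\mathcal F_r]\big|^2\leqslant b(\tau-r)\,b(\tau-t)\,v_t .
\]
By \eqref{varG}, $\Var\ip{u_\tau}{u_t}\leqslant4\beta\,b(\tau-t)v_t$. The Minkowski and Cauchy--Schwarz inequalities yield
\[
\sqrt{\Var\Gamma}\leqslant2\sqrt\beta\int_0^\tau\sqrt{b(\tau-t)\,v_t}\,dt\leqslant2\beta\sigma,
\]
and \eqref{kernel} concludes the proof.
\end{proof}

\step4 Put $K=\rho(\Lambda+M\log n)$ and $F(w)=T(\E Z+\Sigma^{1/2}w)$. We may take $T=F(B_1)$. By Step 0, $F$ is $\sqrt n\,K$-Lipschitz, so the Gaussian Poincar\'e inequality gives
\begin{equation}\label{apriori}
\sigma(T)\leqslant\sqrt n\,K .
\end{equation}
Since $\Sigma\succeq I$, the vector $\Sigma^{1/2}g$ is in law the sum of a standard Gaussian vector and an independent one. Hence $\nabla^2P_sF$ is an average of matrices $\Sigma^{1/2}\,\nabla^2P_sT(z)\,\Sigma^{1/2}$. By \eqref{upper} and Lemma \ref{hess},
\[
-\rho(\Lambda+4M/s)I\preceq\nabla^2P_sF\preceq\rho\Lambda I .
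\]
Let $\varepsilon=n^{-2}$. Proposition \ref{stein} applies with
\[
f=P_\varepsilon F,\qquad\tau=1-\varepsilon,\qquad A=2\rho\Lambda I-\nabla^2f,\qquad b(s)=\rho\Big(3\Lambda+\frac{4M}{s+\varepsilon}\Big).
\]
Here $\beta\leqslant8K$, so $S=f(B_\tau)$ satisfies $\Delta(S)\leqslant32K/\sigma(S)$. Now $S=\E[T\mid\mathcal F_\tau]$, and the Poincar\'e inequality for the increment $B_1-B_\tau$ gives $\|T-S\|_2\leqslant Kn^{-1/2}$. By \eqref{apriori},
\[
\Big(\frac{Kn^{-1/2}}{\sigma(T)}\Big)^{2/3}=\frac K{\sigma(T)}\Big(\frac{\sigma(T)}{nK}\Big)^{1/3}\leqslant\frac K{\sigma(T)} .
\]
Lemma \ref{perturb} yields $\Delta(T)\leqslant69K/\sigma(T)$. \qed

\subsection{The case of unbounded costs}

We prove Theorem \ref{smooth} by a truncation that preserves semiconcavity.

\step1 Fix $i,j$ and write $c=c_{ij}$, $V=(Z_i,Z_j')$ and $m=\E c(V)$. We use the Gaussian inequality
\[
\|\varphi(V)-\E\varphi(V)\|_q\lesssim\sqrt{\rho q}\,\|\nabla\varphi(V)\|_q,\qquad q\geqslant2,
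\]
valid for locally Lipschitz $\varphi$ \cite{Pisier}. Take $q=20\log n$, and apply it first to the $\Lambda$-Lipschitz function $|\nabla c|$ and then to $c$. We find that $\|\nabla c(V)\|_q$ and $\|c(V)-m\|_q$ are at most $b/e$, where
\[
b=C_0\,\rho(\Lambda+L)\log n
\]
and $C_0\geqslant1$ is universal. By Markov's inequality the set $\mathcal G=\{|c-m|\leqslant b,\ |\nabla c|\leqslant b\}$ satisfies $\Prob(V\notin\mathcal G)\leqslant2n^{-20}$.

\step2 Define
\[
\tilde c(w)=\min\Big\{m+b,\ \inf_{w_0\in\mathcal G}\Big[c(w_0)+\ip{\nabla c(w_0)}{w-w_0}+\frac b2|w-w_0|^2\Big]\Big\}.
\]
Since $b\geqslant\Lambda$ the paraboloids lie above $c$, so $\tilde c=c$ on $\mathcal G$. Furthermore $\frac b2|w|^2-\tilde c(w)$ is convex and $|\tilde c-m|\leqslant3b/2$. By H\"older's inequality $\|c(V)-\tilde c(V)\|_2\leqslant3bn^{-5}$.

Let $\tilde T$ be the optimal cost for the $\tilde c_{ij}$. Then $\|T-\tilde T\|_2\leqslant3bn^{-3}$. After adding a common constant, the new costs satisfy $(C1)$ with $b$ in place of $\Lambda$ and with $M=\omega+3b$. Put $K=\rho(b+(\omega+3b)\log n)$. By \eqref{apriori} applied to $\tilde T$ we have $\sigma(T)\lesssim\sqrt n\,K$. As in Step 4 above, Theorem \ref{main} and Lemma \ref{perturb} give $\Delta(T)\lesssim K/\sigma(T)$. \qed

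\subsection{A first special case: Gaussian samples}

We prove Theorems \ref{hilbert} and \ref{Wp}. The variance is bounded below through the response of $T$ to dilations, in the spirit of the Cram\'er--Rao inequality and of \cite{Cha19}.

\step0 Let $b_l\in[0,1]$ be finitely many numbers with $\theta=\sum_lb_l\geqslant1$, and let $x$ be a fixed vector. By concavity of the logarithm, for $u>0$,
\[
\E e^{-u\sum_lb_l(g_l-x_l)^2}\leqslant\prod_l(1+2ub_l)^{-1/2}\leqslant(1+2u)^{-\theta/2}.
\]
Taking $u=1/(2\varepsilon)$ we obtain
\begin{equation}\label{small}
\Prob\Big(\sum_lb_l(g_l-x_l)^2\leqslant\varepsilon\theta\Big)\leqslant(e\varepsilon)^{\theta/2}.
\end{equation}
For $e\varepsilon=(2n)^{-2/\theta}$ a union of $n$ such events has probability at most $1/2$. Thus the minimum of $n$ variables satisfying \eqref{small} is $\gtrsim\theta n^{-2/\theta}$ with probability at least $1/2$.

\step1 We prove Theorem \ref{hilbert}. The costs of the projections on the leading eigenvectors converge to $T_2$ in $L^2$. By Lemma \ref{perturb} we may therefore assume that there are finitely many eigenvalues, all positive. The cost is $c(z,z')=\sum_l\lambda_l(z_l-z_l')^2$ with standard latent variables. So $\omega=0$, $\Lambda=4\lambda_1$ and $L\leqslant4(\sum_l\lambda_l^2)^{1/2}\leqslant4\lambda_1\sqrt\theta$. Theorem \ref{smooth} gives
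\[
\Delta(T_2)\lesssim\lambda_1\sqrt\theta\,(\log n)^2/\sigma(T_2).
\]
Put $b_l=\min(1,\lambda_l^2/\lambda^2)$ and
\[
U=\sum_{i,l}\frac{b_l}{\lambda_l}\big(Z_{il}^2+(Z'_{il})^2-2\big).
\]
Then $\E U=0$ and $\Var U=4n\sum_lb_l^2/\lambda_l^2\leqslant4n\theta/\lambda^2$. Almost everywhere, the gradient of $T_2$ is that of the sum along an optimal permutation $\pi$. Gaussian integration by parts and Step 0 give
\[
\E[T_2U]=2\,\E\sum_{i,l}b_l(Z_{il}-Z'_{\pi(i)l})^2\geqslant2n\,\E\min_j\sum_lb_l(Z_{1l}-Z'_{jl})^2\gtrsim\theta\,n^{1-2/\theta}.
\]
By the Cauchy--Schwarz inequality $\sigma(T_2)\gtrsim\lambda\sqrt\theta\,n^{1/2-2/\theta}$, which proves Theorem \ref{hilbert}.

\step2 We turn to Theorem \ref{Wp}. The data are in law the sum of a standard Gaussian vector and an independent vector. Hence \eqref{small}, with $\theta=d$, applies conditionally to each $|X_i-Y_j|^2$. By Step 0,
\[
\E T_p\geqslant\sum_i\E\min_j|X_i-Y_j|^p\gtrsim d^{p/2}n^{1-p/d}.
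\]
Write the data as $\Sigma^{1/2}g$ with $g$ standard in $\R^{2nd}$. As $T_p$ is $p$-homogeneous in $g$, its covariance with $|g|^2$ is $p\,\E T_p$. Since $\Var|g|^2=4nd$,
\begin{equation}\label{varp}
\sigma(T_p)\gtrsim d^{(p-1)/2}\,n^{1/2-p/d}.
\end{equation}

\step3 Let $\delta=\frac12\sqrt{d/e}\;n^{-2/(d+2)}$. Let $\varphi(t)=t^{p/2}$ for $t\geqslant\delta^2$, continued by its tangent line on $[0,\delta^2]$. Denote by $S$ the optimal cost for $\varphi(|x-y|^2)$. We have $0\leqslant\varphi'\leqslant\delta^{p-2}$ and $|t\varphi''(t)|\leqslant\delta^{p-2}$. Hence $(C2)$ holds with
\[
\Lambda\lesssim\delta^{p-2},\qquad L\lesssim\delta^{p-2}\sqrt{\rho d},\qquad\omega\lesssim\delta^{p-2}\rho d,
\]
and $\omega=0$ if $\Sigma=I$. By Theorem \ref{smooth}, $\Delta(S)\leqslant K/\sigma(S)$ with $K\lesssim\kappa\,\delta^{p-2}\sqrt d\,(\log n)^2$. By \eqref{varp}, $K/\sigma(T_p)\lesssim\kappa\,n^{-\gamma}(\log n)^2$. If $p=2$ then $S=T_p$ and we are done.

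If $p<2$ then $|S-T_p|\leqslant\delta^pN$, where $N$ is the number of pairs $(i,j)$ with $|X_i-Y_j|<\delta$. By \eqref{small} each pair is counted with probability at most $q=2^{-d}n^{-2d/(d+2)}$. Two distinct pairs are both counted with probability at most $q^2$. To see this, condition on everything except the standard component of a point that belongs to only one of them. Thus
\[
\E N^2\leqslant n^2q+n^4q^2\leqslant2^{1-d}n^{8/(d+2)}.
\]
With \eqref{varp} this gives $\|S-T_p\|_2/\sigma(T_p)\lesssim\sqrt d\,2^{-d/2}n^{-\gamma}\lesssim n^{-\gamma}$. Lemma \ref{perturb} concludes the proof. \qed

\subsection{A second special case: samples in the cube}

We prove Theorem \ref{cube}. The optimal permutation $\pi$ is almost surely unique. By exchangeability of the $X_i$, each $\pi(i)$ is uniform and independent of $Y=(Y_j)_j$.

\step1 For $(i)$, Example \ref{regular} and Theorem \ref{main} give $\Delta(T_2)\leqslant C(d,D)\log n/\sigma(T_2)$. It remains to show that $\sigma(T_2)^2\geqslant n^{1-4/d}/C(d,D)$ for large $n$. Let $\psi(x)$ be the optimal cost when $X_1$ is replaced by $x$. Then
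\[
\psi(x)=\min_j\big(|x-Y_j|^2+a_j\big),
\]
where the $a_j$ do not depend on $x$ or $X_1$. We show that $\psi$ has a kink at each $X_i$, $i\geqslant2$.

Let $\pi'$ be optimal for $x=X_i$. Rows $1$ and $i$ are then identical, so $\pi'(1)$ and $\pi'(i)$ may be exchanged. After doing so if necessary, $1$ and $i$ lie in different cycles of $\pi^{-1}\pi'$. On the cycle through $i$, both $\pi$ and $\pi'$ match the same rows optimally to the same columns. We may therefore assume that $\pi'(i)=\pi(i)$. The minimum defining $\psi(X_i)$ is thus attained at the two distinct indices $\pi'(1)$ and $\pi(i)$. The difference $v$ of the corresponding points satisfies $|v|\geqslant\ell_{\pi(i)}$, where $\ell_j=\min_{l\neq j}|Y_l-Y_j|$.

The function
\[
\phi(w)=\psi(X_i+w)+\psi(X_i-w)-2\psi(X_i)-2|w|^2
\]
is concave, vanishes at $0$ and satisfies $\phi(w)\leqslant-2|\ip wv|$. Hence $\phi(w)-\phi(2w)\geqslant-\phi(w)\geqslant2|\ip wv|$. Let $\chi$ be the uniform density on the ball $\{|x|\leqslant r\}$ minus the uniform density on $\{|x|\leqslant2r\}$. Averaging over $|w|\leqslant r$ gives, for some $\alpha_d>0$,
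\begin{equation}\label{kink}
\int\psi(x)\chi(x-X_i)\,dx\geqslant\alpha_d\,r\,\ell_{\pi(i)}-3r^2 .
\end{equation}

\step2 Choose $t$ such that a ball of radius $t$ has volume $1/(4nD)$. Put $r=\alpha_dt/8$ and $\Omega=[2r,1-2r]^d$. Then $\Prob(\ell_{\pi(i)}<t)\leqslant1/4$, and $\Prob(X_i\notin\Omega)\leqslant1/4$ for large $n$. Let $m=\lceil n/2\rceil$ and
\[
h(x)=\sum_{i=2}^m1_\Omega(X_i)\,\chi(x-X_i).
\]
This function is supported in the cube and has integral zero. By \eqref{kink} and by independence respectively,
\[
\E\int\psi h\geqslant(m-1)r^2,\qquad\E\int h^2\leqslant n\|\chi\|_2^2+4D^2n^2\leqslant C(d,D)\,n^2 .
\]
Put $\psi_l(x)=\E[\psi(x)\mid Y,X_2,\dots,X_l]$ and $V_l=\E\Var_\mu(\psi_l)$. In the first inequality $\psi$ may be replaced by $\psi_m-\int\psi_m\,d\mu$. The Cauchy--Schwarz inequality then gives $V_m\geqslant r^4/C(d,D)$.

The sequence $V_l$ is nondecreasing by Jensen's inequality. Reveal $Y$ and then the $X_i$ one at a time. By symmetry $V_l$ is the variance of the martingale increment of $T_2$ due to the $l$-th of them. Hence $\sigma(T_2)^2\geqslant nV_m/2$. Since $r$ has order $n^{-1/d}$, this proves $(i)$.

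\step3 For $(ii)$ we work on $[-1/2,1/2]^d$. The latent cost is $\sum_l(\Phi(z_l)-\Phi(z_l'))^2$, so $\omega=0$, $\Lambda\lesssim1$ and $L\lesssim\sqrt d$. Theorem \ref{smooth} gives $\Delta(T_2)\lesssim\sqrt d\,(\log n)^2/\sigma(T_2)$.

Let $\xi$ and $\xi'$ be the first coordinates of $X_1$ and $Y_{\pi(1)}$, which are both uniform. Put $\varphi(x)=\E[T_2\mid\xi=x]-\E T_2$. The $nd$ coordinates of the $X_i$ are independent and play symmetric roles, so
\[
\sigma(T_2)^2\geqslant nd\,\E\varphi(\xi)^2,\qquad a:=\E(\xi-\xi')^2=\frac{\E T_2}{nd}\leqslant\frac16 .
\]
A ball of radius $t$ has volume at most $(2\pi et^2/d)^{d/2}$. A union bound for the nearest neighbour of $X_1$ among the $Y_j$ therefore gives $a\gtrsim n^{-2/d}$.

Now replace $\xi$ by $(1-a)\xi$ and keep the permutation $\pi$. As $2\,\E[\xi(\xi-\xi')]=a$, we get
\[
\E\varphi((1-a)\xi)\leqslant-a^2+a^2/12 .
\]
The chi-square divergence of the law of $(1-a)\xi$ from that of $\xi$ is $a/(1-a)$, and $\E\varphi(\xi)=0$. By the Cauchy--Schwarz inequality $\E\varphi(\xi)^2\gtrsim a^3$. Hence $\sigma(T_2)^2\gtrsim d\,n^{1-6/d}$, which proves $(ii)$. \qed

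\begin{thebibliography}{99}\small
\bibitem{BF} P. Berthet, J.-C. Fort. Weak convergence of empirical Wasserstein type distances. arXiv:1911.02389, 2019.
\bibitem{BFK} P. Berthet, J.-C. Fort, T. Klein. A central limit theorem for Wasserstein type distances between two distinct univariate distributions. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 56, 2020.
\bibitem{Cha09} S. Chatterjee. Fluctuations of eigenvalues and second order Poincar\'e inequalities. \emph{Probab. Theory Related Fields} 143, 2009.
\bibitem{Cha19} S. Chatterjee. A general method for lower bounds on fluctuations of random variables. \emph{Ann. Probab.} 47, 2019.
\bibitem{DMT} M. D'Achille, F. Mattesini, D. Trevisan. Concentration for random Euclidean combinatorial optimization. arXiv:2602.21851, 2026.
\bibitem{dBGL} E. del Barrio, A. Gonz\'alez-Sanz, J.-M. Loubes. Central limit theorems for general transportation costs. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 60, 2024.
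\bibitem{survey} E. del Barrio, A. Gonz\'alez-Sanz, J.-M. Loubes, D. Rodr\'iguez-V\'itores. Distributional limit theory for optimal transport. arXiv:2505.19104, 2025.
\bibitem{dBL} E. del Barrio, J.-M. Loubes. Central limit theorems for empirical transportation cost in general dimension. \emph{Ann. Probab.} 47, 2019.
\bibitem{Feng} S. Feng. Fluctuations of the quadratic matching cost on the flat torus: dimensions five and higher. arXiv:2610.14304, 2026.
\bibitem{FM} S. Feng, G. Mordant. Fluctuations of the quadratic matching cost on the flat torus: dimensions two, three and four. arXiv:2609.26597, 2026.
\bibitem{GKT} M. Goldman, L. Koch, D. Trevisan. Large-scale regularity theory for optimal $p$-transport maps and application to concentration in the matching problem. arXiv:2611.25660, 2026.
\bibitem{HM} H. Hirai, K. Murota. M-convex functions and tree metrics. \emph{Japan J. Indust. Appl. Math.} 21, 2004.
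\bibitem{Mordant} G. Mordant. A central limit theorem for the random assignment problem. arXiv:2608.05123, 2026.
\bibitem{NP} I. Nourdin, G. Peccati. \emph{Normal Approximations with Malliavin Calculus}. Cambridge University Press, 2012.
\bibitem{Pisier} G. Pisier. Probabilistic methods in the geometry of Banach spaces. \emph{Lecture Notes in Math.} 1206, Springer, 1986.
\bibitem{RGP} H. Reijnierse, A. van Gellekom, J. Potters. Verifying gross substitutability. \emph{Economic Theory} 20, 2002.
\bibitem{Shapley} L. S. Shapley. Complements and substitutes in the optimal assignment problem. \emph{Naval Res. Logist. Quart.} 9, 1962.
\end{thebibliography}

\end{document}
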